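\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{fac}[equation]{Fact}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\newtheorem*{thmintro}{Theorem (special case of \ref{thm:main})}
\theoremstyle{definition}
\newtheorem{dfi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\kb}{\overline{k}}
\newcommand{\MM}{\mathbf{MM}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
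\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}

\title{An algorithm for Mumford--Tate and motivic Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  The motivic Galois group of a variety is the limit of a computable
  decreasing sequence of algebraic groups, but in general one cannot
  tell when the limit has been reached. We solve this problem over
  number fields for all motives generated by 1-motives and mixed Tate
  motives. In particular, the Mumford--Tate group and the Hodge classes
  of an abelian variety are computable. Neither the Hodge conjecture nor
  the Mumford--Tate conjecture is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

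\subsection*{Motivic Galois groups and algorithms}

Let $k\subset\CC$ be a number field, $X$ a variety over $k$, and
$Y\subset X$ a closed subvariety. Nori's theory attaches to these data a
motive $M=\hh^{n}(X,Y)$ and an algebraic group $G(M)$ over $\Q$, its
\emph{motivic Galois group}, which acts on the singular cohomology of the
pair. This group is expected to govern the Hodge structure, the Galois
representations and the periods of $M$ at once. For $M=\hh^{1}(A)$, with
$A$ an abelian variety, its identity component is the Mumford--Tate group
of $A$.

Can one compute $G(M)$ from the equations of $X$ and $Y$? Every geometric
construction imposes a condition on the group, and by running through all
constructions one obtains a decreasing sequence of groups which is
eventually equal to $G(M)$. What is missing is a way to know that no
further condition will turn up. Numerical periods do not provide one:
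they can show that a given class is not a Hodge class, but there are
infinitely many classes to exclude (see \cite{Simpson} for a discussion).
The Galois action on $\ell$-adic cohomology does bound $G(M)$ from below.
However, already for abelian varieties the sharpness of this bound is the
Mumford--Tate conjecture.

The difficulty is visible for an abelian fourfold with geometric
endomorphism ring $\Z$. Its Mumford--Tate group is either
$\mathrm{GSp}_{8}$ or a form of $\Gm\cdot\mathrm{SL}_{2}^{3}$, and the same
alternative holds for the connected $\ell$-adic monodromy group
\cite{Mumford,MZ}. If the first were large and the second small, the
upper and the lower bounds would never meet.

\subsection*{Main result}

We show that the group can be computed whether or not this happens.

\begin{thmintro}
  There is an algorithm which computes equations for $G(M)$, where
  $M=\hh^{n}(X,Y)$, provided that over $\overline{\Q}$ the motive $M$
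  belongs to the Tannakian category generated by 1-motives and mixed Tate
  motives.
\end{thmintro}

The algorithm is given only $k$, $X$, $Y$ and $n$. It returns the whole
group, including its unipotent radical and its connected components. The
hypothesis holds for $\hh^{1}$ of any pair. It holds for the cohomology of
products of curves, abelian varieties, K3 surfaces and cubic fourfolds
\cite{Andre96}, and for the motives underlying multiple zeta values and
multiple polylogarithms at algebraic points \cite{DG}. As consequences
(Corollary~\ref{cor:applications}) one can compute the Mumford--Tate group
of any abelian variety or 1-motive over $\overline{\Q}$, the Hodge classes
on the products just listed, and the morphisms between two motives as in
the theorem.

Several related invariants were known to be computable. For the
endomorphism ring of an abelian variety see \cite{Lombardo,CMSV}. For
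Picard groups of K3 surfaces see \cite{HKT,Charles,PTvL}; the last of these
papers also computes ranks of cycle groups in general, assuming the Tate
conjecture. Zywina \cite{Zywina} recovers the root datum of the monodromy
group of an abelian variety from Frobenius polynomials, under hypotheses
which include the Mumford--Tate conjecture. Sert\"oz, Ouaknine and Worrell
\cite{SOW} compute the \emph{linear} relations among periods of 1-motives,
which are again governed by endomorphisms. As the fourfold above shows,
endomorphisms do not determine the group. To our knowledge no
unconditional algorithm has appeared for the Mumford--Tate group of a
general abelian variety, even in dimension four.

We make no claim about running time: the algorithm contains several
unbounded searches. For arbitrary motives the problem remains open.

\subsection*{About the proof}

The reductive and the unipotent part of $G(M)$ are treated by different
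means.
\begin{itemize}
\item Let $\fg$ be the Mumford--Tate Lie algebra of a Jacobian. We bound
  the discriminant of the lattice of integral points of $\fg$ before
  knowing $\fg$. This leaves finitely many candidates for the orthogonal
  projector onto $\fg$. Each of them is either refuted by a numerical
  computation or confirmed by a geometric construction.
\item For the unipotent radical and the group of components the
  $\ell$-adic lower bound is sharp. For the radical this rests on theorems
  of Jossen and Soul\'e. We express the bound in a form which can be
  checked modulo a power of $\ell$, and which does not involve the size of
  the reductive part of the Galois image.
\end{itemize}
The reason one can bound the discriminant is the following. The Galois
image may be smaller than the Mumford--Tate group, but its \emph{linear
span} contains $\fg$. The isogeny estimates of Masser and W\"ustholz
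control this span integrally, at all primes at once. If the trace form on
$\fg$ degenerated modulo a large prime, its radical would consist of
nilpotent matrices and be normalized by Galois. This would force the trace
form on the span to degenerate as well.

Deducing integral forms of Tate's theorem from isogeny estimates goes back
to \cite{MW}. Such statements have been used to study integral models of
monodromy groups by Wintenberger \cite{Wintenberger}, and Galois orbits in
Shimura varieties by Richard and Yafaev \cite{RY}. Our proof of nilpotence
is adapted from the classical proof of Cartan's criterion.

\subsection*{Outline of the article}

In \S\ref{sec:nori} we review Nori's group and describe the upper and lower
bounds which an algorithm has at its disposal. The computations in singular
and \'etale cohomology behind them are explained in
appendix~\ref{sec:coh}. The discriminant bound is proved in
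\S\ref{sec:disc}, first for Lie algebras over valued fields and then for
Jacobians. It is used in \S\ref{sec:curves} to compute the Mumford--Tate
Lie algebra of a curve. The unipotent radical is the subject of
\S\ref{sec:unipotent}. In \S\ref{sec:main} we assemble the algorithm and
draw the consequences.

\subsection*{Notation and conventions}

We write $\kb$ for the algebraic closure of $k$ in $\CC$, and
$\Gamma=\Gal(\kb/k)$. Varieties are reduced and quasi-projective, and are
given by equations. A motive and its Betti realization are denoted by the
same letter. Reductive groups need not be connected. If $L$ is a free
module of square matrices with basis $(x_{i})$, we set
$\disc(L)=\det(\tr(x_{i}x_{j}))$. This is well defined up to a unit.

A property is \emph{semi-decidable} if there is a procedure which halts
exactly when it holds. Countably many procedures can be run in parallel. To
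\emph{compute} a subgroup of $\GL(M)$ is to give equations for it in a basis
of explicit simplicial cocycles. Lie algebras, identity components, numbers
of components, linear spans and images of algebraic groups over $\Q$ can be
computed from equations by elimination theory, and we do so without comment.

\section{Nori's Galois group}\label{sec:nori}

This section collects what we need about Nori motives, following \cite{HMS}.
We then approximate their Galois groups from above
(Proposition~\ref{pro:upper}) and from below (Proposition~\ref{pro:lower}).

\subsection{Recollections}

A \emph{vertex} is a triple $v=(X,Y,n)$ with $X$ a variety over $k$,
$Y\subset X$ closed, and $n\geq0$. Set
$\hh(v)=\hh^{n}(X^{\an},Y^{\an};\Q)$. Morphisms of pairs, and triples
$X\supset Y\supset Z$, give rise to pullback and coboundary maps between
these spaces, which we call \emph{edge maps}. The vertex is \emph{good} if
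the integral cohomology of the pair is free and concentrated in degree $n$.
The product of two good vertices is good, and there is a K\"unneth
isomorphism $\hh(v\times w)\cong\hh(v)\otimes\hh(w)$.

Nori's category $\MM(k)$ is the category of finite dimensional
representations of an affine group scheme $\mathcal{G}$ over $\Q$. By its
construction \cite[Ch.~7--9]{HMS}, a point of $\mathcal{G}$ with values in a
$\Q$-algebra $S$ is a family of automorphisms $g_{v}$ of $\hh(v)\otimes S$
such that
\begin{equation}\label{eq:relations}
  \begin{gathered}
    \text{the $g_{v}$ commute with all edge maps,}\qquad
    g_{(\operatorname{Spec}k,\emptyset,0)}=1,\\
    g_{v\times w}=g_{v}\otimes g_{w}\quad\text{for good $v$ and $w$.}
  \end{gathered}
\end{equation}

For $M\in\MM(k)$ let $G(M)$ be the image of $\mathcal{G}$ in $\GL(M)$, and
$U(M)$ its unipotent radical. The base change of $M$ to $\kb$ is denoted by
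$\overline{M}$. The action of $\Gamma$ on \'etale cohomology satisfies
\eqref{eq:relations}, and hence defines a homomorphism
\[
  \rho_{\ell}:\Gamma\to G(M)(\Q_{\ell}).
\]
We write $G_{\ell}(M)\subset G(M)_{\Q_{\ell}}$ for the Zariski closure of its
image.

\begin{fac}[{\cite[Ch.~9, 10]{HMS}, \cite{Arapura}}]\label{fac:nori}
  Let $M\in\MM(k)$.
  \begin{enumerate}
  \item $G(\overline{M})$ is a normal subgroup of finite index in $G(M)$.
    The quotient is a constant group onto which $\Gamma$ surjects via
    $\rho_{\ell}$.
  \item $M$ has a weight filtration $W$, and $\gr^{W}$ is an exact tensor
    functor. At almost all places, geometric Frobenius acts on
    $\gr^{W}_{w}M\otimes\Q_{\ell}$ with eigenvalues of weight $w$.
  \item Sums of pure motives form a semisimple category, equivalent to
    Andr\'e's. In particular $U(M)$ is the kernel of the action of $G(M)$ on
    $\gr^{W}M$.
  \end{enumerate}
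\end{fac}

We view 1-motives up to isogeny as Nori motives, as in \cite{ABV}.

\begin{fac}[{Andr\'e \cite{Andre96,Andre21}}]\label{fac:andre}
  If $M$ is a 1-motive or the dual of one, then $G(\overline{M})$ is the
  Mumford--Tate group of $M$. In particular it is connected.
\end{fac}

\subsection{Upper bounds}

Call a motive \emph{presented} if it is given as a finite direct sum of
motives $\hh(v)$. The input of each of our algorithms is a presented motive.

\begin{pro}\label{pro:upper}
  Given a presented motive $M$, one can enumerate a sequence of algebraic
  subgroups of $\GL(M)$ which preserve the given summands, all contain
  $G(M)$, and are eventually equal to $G(M)$.
\end{pro}
\begin{proof}
  The algebra $\mathcal{O}(\mathcal{G})$ is generated by the entries of the
  matrices $g_{v}$ and the inverses of their determinants, subject to
  \eqref{eq:relations}. By Fact~\ref{fac:betti} these generators and
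  relations can be enumerated. Let $P\subset\GL(M)$ be the block diagonal
  subgroup. Let $I_{j}\subset\mathcal{O}(P)$ be obtained from the first $j$
  relations by eliminating all other variables. These ideals increase, and
  their union is the kernel of $\mathcal{O}(P)\to\mathcal{O}(\mathcal{G})$,
  which is the ideal of $G(M)$. Since $\mathcal{O}(P)$ is noetherian, the
  sequence is stationary. We keep those $I_{j}$ which define subgroups.
\end{proof}

The groups in this sequence will be called the \emph{majorants} of $G(M)$.

\subsection{Lower bounds}

\begin{pro}\label{pro:lower}
  Let $M$ be a presented motive, $\ell$ a prime, and $\Phi$ a regular
  function on $\GL(M)^{t}$ defined over $\Q$. It is semi-decidable whether
  there are $\sigma_{1},\dots,\sigma_{t}\in\Gamma$ with
  $\Phi(\rho_{\ell}(\sigma_{1}),\dots,\rho_{\ell}(\sigma_{t}))\neq0$.
\end{pro}
\begin{proof}
  Choose a basis of integral cohomology modulo torsion. After multiplying by
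  an integer and by powers of the determinants, $\Phi$ is a polynomial with
  integer coefficients in the matrix entries. The group
  $\hh^{n}(X^{\an},Y^{\an};\Z)/\ell^{j}$ is a $\Gamma$-submodule of
  $\hh^{n}(X^{\an},Y^{\an};\Z/\ell^{j})$. Hence Lemma~\ref{lem:galois} gives
  the finite set $\rho_{\ell}(\Gamma)\bmod\ell^{j}$. For $j=1,2,\dots$ we
  evaluate $\Phi$ modulo $\ell^{j}$ on all $t$-tuples from this set, and stop
  at the first nonzero value.
\end{proof}

\section{Discriminants}\label{sec:disc}

The aim of this section is to bound the discriminant of the Mumford--Tate
Lie algebra of a curve (Proposition~\ref{pro:disc}).

We use two results of Chevalley on Lie algebras of matrices over an
algebraically closed field of characteristic 0 \cite[\S7]{Borel}. First, a Lie
algebra generated by algebraic Lie algebras is algebraic. An idempotent $e$
spans the Lie algebra of the group $\{ze+1-e\mid z\neq 0\}$, so \emph{a Lie
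algebra spanned by idempotents is algebraic}. Second, let $x$ belong to an
algebraic Lie algebra, and let $\varphi$ be a $\Q$-linear form on the
$\Q$-span of its eigenvalues. Then the Lie algebra also contains the operator
which acts by $\varphi(\lambda)$ on the generalized $\lambda$-eigenspace of
$x$, for each $\lambda$. Such an operator is called a \emph{replica} of $x$.

\subsection{Lie algebras over valued fields}

\begin{dfi}
  A \emph{configuration of rank $r$} consists of
  \begin{itemize}
  \item an algebraically closed field $K$ of characteristic 0 with a valuation
    ring $O$ (of any rank, possibly $O=K$),
  \item a Lie subalgebra $\fg\subset\mathrm{M}_{r}(K)$ spanned by idempotents,
  \item matrices $\gamma_{1},\dots,\gamma_{t}\in\GL_{r}(O)$ which normalize
    $\fg$, whose $K$-span contains $\fg$, and for which
    $\delta:=\det(\tr(\gamma_{i}\gamma_{j}))$ is nonzero.
  \end{itemize}
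  We set $\fg_{O}=\fg\cap\mathrm{M}_{r}(O)$ and $D=\disc(\fg_{O})$.
\end{dfi}

Finitely generated torsion-free $O$-modules are free. Hence $\fg_{O}$ is a
free direct summand of $\mathrm{M}_{r}(O)$, and $D$ is defined. Note also that
$t\leq r^{2}$.

\begin{lem}\label{lem:unit}
  If $\Q\subset O$ and $\delta$ is a unit, then $D$ is a unit.
\end{lem}
\begin{proof}
  Let $\mathfrak{m}$ be the maximal ideal and $\kappa$ the residue field. Let
  $\overline{\fg}\subset\mathrm{M}_{r}(\kappa)$ be the reduction of $\fg_{O}$,
  and $\fr\subset\overline{\fg}$ the radical of the trace form. This is a Lie
  ideal, normalized by each $\overline{\gamma}_{i}$. We have to show $\fr=0$.
  Let $x\in\fg_{O}$ have reduction $\overline{x}\in\fr$.

  We claim that $\overline{x}$ is nilpotent. The eigenvalues of $x$ lie in
  $O$. Grouping them by residue class, write the characteristic polynomial as
  $\prod_{a}P_{a}$, where $a$ runs through the eigenvalues of $\overline{x}$
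  and $P_{a}$ reduces to $(T-a)^{m_{a}}$. The $P_{a}$ are pairwise comaximal in
  $O[T]$. Therefore the corresponding projectors $p_{a}$ lie in $O[x]$. For a
  $\Q$-linear map $f:\kappa\to\Q$ set
  \[
    y=\sum_{a}f(a)\,p_{a}\in\mathrm{M}_{r}(O).
  \]
  This is the replica of $x$ attached to the $\Q$-linear form
  $O\to\kappa\xrightarrow{f}\Q$. Thus $y\in\fg_{O}$, and
  \[
    0=\tr(\overline{x}\,\overline{y})=\sum_{a}m_{a}f(a)\,a .
  \]
  Applying $f$ gives $\sum_{a}m_{a}f(a)^{2}=0$, so that all $f(a)$ vanish. As
  $f$ was arbitrary, 0 is the only eigenvalue of $\overline{x}$. This proves
  the claim.

  Define subspaces of $\kappa^{r}$ by $F_{0}=0$ and
  $F_{j+1}=\{v\mid\fr v\subset F_{j}\}$. They exhaust $\kappa^{r}$ by Engel's
  theorem, and they are stable under the $\overline{\gamma}_{i}$. Hence
  $\overline{x}\,\overline{\gamma}_{i}$ maps $F_{j+1}$ into $F_{j}$, and
  $\tr(x\gamma_{i})\in\mathfrak{m}$ for all $i$. Now write
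  $x=\sum_{j}b_{j}\gamma_{j}$ with $b_{j}\in K$. The matrix
  $(\tr(\gamma_{i}\gamma_{j}))$ is invertible over $O$, so all $b_{j}$ lie in
  $\mathfrak{m}$. We conclude that $\overline{x}=0$.
\end{proof}

The lemma formally implies a quantitative statement, valid in every residue
characteristic.

\begin{pro}\label{pro:uniform}
  Given $r$, one can compute an integer $s=s(r)\geq1$ such that $D$ divides
  $(s!\,\delta)^{s}$ in $O$, for every configuration of rank $r$.
\end{pro}
\begin{proof}
  Fix $t\leq r^{2}$ and $d=\dim\fg\leq r^{2}$. A configuration can be encoded
  by the $\gamma_{i}$ together with a basis $x_{1},\dots,x_{d}$ of $\fg_{O}$.
  The condition on the $x_{i}$ is that they have entries in $O$ and that some
  $d\times d$ minor of their coordinate matrix is a unit. This and all the
  other conditions are first order in the language of valued fields. So the
  assertion of the proposition for a given $s$ is a first order sentence
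  $\theta_{s}$. Clearly $\theta_{s}$ implies $\theta_{s+1}$.

  Suppose that each $\theta_{s}$ fails in some algebraically closed valued
  field of characteristic 0. By the compactness theorem there is then a single
  configuration in which $D$ divides none of the elements $(s!\,\delta)^{s}$.
  Let $O'$ be the localization of $O$ at the elements $m\delta^{j}$, with
  $m\geq1$ and $j\geq0$. This is a valuation ring of $K$ which contains $\Q$
  and in which $\delta$ is a unit. The $x_{i}$ form a basis of $\fg_{O'}$. By
  Lemma~\ref{lem:unit}, $D$ is a unit of $O'$. In other words $D$ divides some
  $m\delta^{j}$ in $O$, a contradiction.

  Thus some $\theta_{s}$ follows from the axioms of algebraically closed valued
  fields of characteristic 0. These axioms can be listed. By the completeness
  theorem, we find such an $s$ by enumerating formal proofs.
\end{proof}

\subsection{Jacobians}\label{sec:jacobians}

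Let $C$ be a smooth projective geometrically connected curve over $k$, of genus
$g\geq1$, with Jacobian $A$. We fix the following notation until the end of
\S\ref{sec:curves}:
\[
  N=\hh^{1}(C),\quad\Lambda=\hh^{1}(C^{\an};\Z),\quad r=2g,\quad
  \fg=\Lie G(N),\quad\fg_{\Z}=\fg\cap\End(\Lambda).
\]
Let $e\in\End(N_{\CC})$ be the projector onto $\hh^{1,0}$ along $\hh^{0,1}$. By
Fact~\ref{fac:andre}, the identity component $G(N)^{0}$ is the smallest
$\Q$-subgroup of $\GL(N)$ whose complex points contain the elements $ze+1-e$
for $z\in\CC^{\times}$. Equivalently, it is the smallest one whose complex Lie
algebra contains $e$.

\begin{lem}\label{lem:idempotents}
  The space $\fg_{\CC}$ is spanned by the idempotents $h\,\tau(e)\,h^{-1}$, with
  $h\in G(N)^{0}(\CC)$ and $\tau\in\operatorname{Aut}(\CC)$.
\end{lem}
\begin{proof}
  Their span is stable under $G(N)^{0}(\CC)$, hence an ideal of $\fg_{\CC}$. It
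  is therefore the Lie algebra of a connected algebraic subgroup. This subgroup
  is stable under $\operatorname{Aut}(\CC)$, hence defined over $\Q$, and its Lie
  algebra contains $e$. So it is all of $G(N)^{0}$.
\end{proof}

The arithmetic input is the isogeny theorem of Masser and W\"ustholz, in the
explicit form due to Gaudron and R\'emond, together with a bound for the stable
Faltings height $h_{F}$.

\begin{fac}\label{fac:isogeny}\mbox{}
  \begin{enumerate}
  \item \textup{(\cite[Th.~1.4]{GR})} If $A_{1}$ and $A_{2}$ are $k$-isogenous
    abelian varieties of dimension $n$, there is a $k$-isogeny $A_{1}\to A_{2}$ of
    degree at most
    \[
      \bigl((14n)^{64n^{2}}[k:\Q]\max(h_{F}(A_{1}),\log[k:\Q],1)^{2}\bigr)^{1024n^{3}}.
    \]
  \item \textup{(\cite[Thm.~1.1.1]{Javanpeykar})} If $C_{\kb}$ admits a Belyi map
    of degree $b$, then $h_{F}(A)\leq13\cdot10^{6}\,g\,b^{5}$.
  \end{enumerate}
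\end{fac}

The usual normalizations of $h_{F}$ differ by explicit multiples of the
dimension, which is harmless here. A Belyi map exists and can be found by search,
and $h_{F}(A^{r})=r\,h_{F}(A)$. Taking the factorial of the resulting bound, we
can therefore compute an integer $m\geq1$ with the following property:
\begin{equation}\label{eq:m}
  \parbox{0.8\textwidth}{every abelian variety which is $k$-isogenous to $A^{r}$
  receives a $k$-isogeny from $A^{r}$ of degree dividing $m$.}
\end{equation}

Write $\Lambda_{\ell}=\Lambda\otimes\Z_{\ell}$. Up to a twist by the cyclotomic
character this is the Tate module of $A$. The twist changes neither the
$\Gamma$-stable lattices nor the $\Z_{\ell}$-span
$R_{\ell}\subset\End(\Lambda_{\ell})$ of $\rho_{\ell}(\Gamma)$. Let
$B\subset\End(\Lambda)$ be the commutant of $\End_{k}(A)$, and
$B_{\ell}=B\otimes\Z_{\ell}$. The algebra $B_{\Q}$ is semisimple, so
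$\disc(B)\neq0$. Endomorphisms of $A$ act on $N$ by morphisms of motives, so
$G(N)$ and $\fg$ are contained in $B_{\Q}$.

\begin{lem}\label{lem:span}
  For every prime $\ell$ we have $mB_{\ell}\subset R_{\ell}\subset B_{\ell}$.
  Moreover, $B$ can be computed.
\end{lem}
\begin{proof}
  The second inclusion is clear. For the first, let $\Gamma$ act on
  $E=\End(\Lambda_{\ell})\cong\Lambda_{\ell}^{r}$ by left multiplication. Up to
  the twist, $E$ is the Tate module of $A^{r}$. The stable sublattice
  $L_{j}=R_{\ell}+\ell^{j}E$ is the image of the Tate module of an abelian variety
  $A_{j}$ under a $k$-isogeny $A_{j}\to A^{r}$. Composing with an isogeny
  $A^{r}\to A_{j}$ as in \eqref{eq:m}, we obtain $u\in\End_{k}(A^{r})$ with
  \[
    mL_{j}\subset u(E)\subset L_{j}.
  \]
  Since $u$ commutes with left multiplication by $B_{\ell}$, the lattice $u(E)$ is
  a left $B_{\ell}$-module. It contains $m\cdot1$. Therefore
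  $mB_{\ell}\subset L_{j}$ for all $j$, and $\bigcap_{j}L_{j}=R_{\ell}$.

  It follows that $B_{\Q}$ is the linear span of $G(N)$, and that
  $\rho_{\ell}(\Gamma)$ spans $B\otimes\Q_{\ell}$. Fix $\ell$. For each majorant
  $G'$ of $G(N)$ compute its linear span $B'\supset B_{\Q}$, and use
  Proposition~\ref{pro:lower} to look for $\dim B'$ linearly independent elements
  of $\rho_{\ell}(\Gamma)$. This search succeeds exactly when $B'=B_{\Q}$, which is
  the case for some $G'$. Finally $B=B_{\Q}\cap\End(\Lambda)$.
\end{proof}

\begin{pro}\label{pro:disc}
  Given $C$, one can compute a positive integer $\Delta$ which is divisible by
  $\disc(\fg_{\Z})$.
\end{pro}
\begin{proof}
  Put $\delta_{0}=m^{2r^{2}}|\disc(B)|$ and $\Delta=(s!\,\delta_{0})^{s}$, with
  $s=s(r)$ as in Proposition~\ref{pro:uniform}. Let $\ell$ be any prime. By
  Nakayama's lemma, $R_{\ell}$ has a basis $\gamma_{1},\dots,\gamma_{t}$
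  consisting of elements of $\rho_{\ell}(\Gamma)$. These lie in
  $G(N)(\Q_{\ell})$, so they normalize $\fg\otimes\Q_{\ell}$. By
  Lemma~\ref{lem:span} their span contains $\fg$, and
  \[
    \delta=\det(\tr(\gamma_{i}\gamma_{j}))
  \]
  equals $[B_{\ell}:R_{\ell}]^{2}\disc(B)$ up to a unit. Hence $\delta$ divides
  $\delta_{0}$ in $\Z_{\ell}$. By Lemma~\ref{lem:idempotents}, transported along a
  field isomorphism $\CC\cong\overline{\Q}_{\ell}$, the Lie algebra
  $\fg\otimes\overline{\Q}_{\ell}$ is spanned by idempotents. We thus have a
  configuration over $\overline{\Q}_{\ell}$, with $D=\disc(\fg_{\Z})$. It follows
  that $\disc(\fg_{\Z})$ divides $\Delta$ in $\Z_{\ell}$. As $\ell$ was arbitrary,
  it does so in $\Z$.
\end{proof}

\section{The Mumford--Tate group of a curve}\label{sec:curves}

We keep the notation of \S\ref{sec:jacobians}. The discriminant bound will now be
combined with the Hodge metric to reduce the computation of $\fg$ to finitely many
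yes-or-no questions.

The subspace $\hh^{1,0}\subset N_{\CC}$ is spanned by the period vectors of a basis
of regular differentials on $C$. Their entries are integrals of algebraic
differentials along semi-algebraic paths. So the matrix $e$ can be approximated to
any prescribed accuracy. The same is then true for the Weil operator $J=i(2e-1)$,
and for the Hodge inner product $\pm\psi(x,Jy)$ on $N_{\R}$, where $\psi$ is the cup
product form. We give $\End(N_{\R})$ the inner product $\tr(x^{*}y)$, where $x^{*}$
is the adjoint of $x$.

\begin{lem}\label{lem:projector}
  Let $\pi:\End(N)\to\End(N)$ be the projector onto $\fg$ which is orthogonal for
  the trace form. Then $\pi$ commutes with $\ad(\fg)$ and has operator norm at most
  1. Moreover, $\Delta\pi$ preserves $\End(\Lambda)$.
\end{lem}
\begin{proof}
  The trace form is nondegenerate on $\fg$ by Proposition~\ref{pro:disc}, so $\pi$
  is defined. It commutes with $\ad(\fg)$ because the form is invariant. By Cramer's
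  rule $\disc(\fg_{\Z})\pi$ maps $\End(\Lambda)$ into $\fg_{\Z}$, which gives the
  last assertion.

  The Mumford--Tate group contains the scalars and consists of similitudes of
  $\psi$. Hence $\fg$ is stable under the adjunction $x\mapsto x^{\dagger}$ for
  $\psi$. Also $J$ is a real point of the Mumford--Tate group. Since
  $x^{*}=J^{-1}x^{\dagger}J$, the space $\fg_{\R}$ is stable under $x\mapsto x^{*}$.
  Its orthogonal complements for $\tr(xy)$ and for $\tr(x^{*}y)$ therefore agree. So
  $\pi$ is an orthogonal projector for the inner product as well.
\end{proof}

\begin{pro}\label{pro:curve}
  Given $C$, one can compute $\fg=\Lie G(\hh^{1}(C))$.
\end{pro}
\begin{proof}
  From an approximation to the inner product we obtain a bound for the matrix
  entries of all endomorphisms of $\End(N_{\R})$ of norm at most $\Delta$. By
  Lemma~\ref{lem:projector} we can thus list a finite set $\mathcal{P}$ of
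  endomorphisms of the lattice $\End(\Lambda)$ which contains $\Delta\pi$.

  We claim that for $P\in\mathcal{P}$ the following are equivalent:
  \begin{enumerate}[label=(\alph*)]
  \item $P$ commutes with $\ad(e)$, and $P(e)=\Delta e$;
  \item $P$ commutes with $\ad(\fg)$, and $P(x)=\Delta x$ for all $x\in\fg$.
  \end{enumerate}
  As $e\in\fg_{\CC}$, (b) implies (a). Assume (a). The stabilizer of $P$ in $\GL(N)$
  is defined over $\Q$ and has $e$ in its complex Lie algebra. So it contains
  $G(N)^{0}$, and $P$ commutes with $\ad(\fg)$. The space
  $\ker(P-\Delta)\otimes\CC$ is then stable under $G(N)^{0}(\CC)$ and under
  $\operatorname{Aut}(\CC)$, and it contains $e$. By Lemma~\ref{lem:idempotents} it
  contains $\fg$. This proves the claim.

  The failure of (a) is semi-decidable, by approximating $e$. Condition (b) is
  semi-decidable too: it holds if and only if it holds with $\fg$ replaced by the Lie
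  algebra of some majorant. Running both procedures, we determine the set
  $\mathcal{P}'$ of those $P\in\mathcal{P}$ which satisfy (b). It contains
  $\Delta\pi$, and therefore
  \[
    \fg=\bigcap_{P\in\mathcal{P}'}\ker(P-\Delta).\qedhere
  \]
\end{proof}

\section{The unipotent radical}\label{sec:unipotent}

We now turn to mixed motives. We first give a criterion for a subgroup to contain
the unipotent radical. Then we check that Galois images do so for the motives of the
introduction (Proposition~\ref{pro:kummer}).

\subsection{A criterion}\label{sec:criterion}

Let $G'$ be a linear algebraic group over a field of characteristic 0, with
unipotent radical $U'$. The vector group $V=U'/[U',U']$ is a representation of the
reductive group $G'/U'$. By a \emph{Levi cocycle} we mean a morphism of varieties
$c:G'\to V$ which restricts to the projection on $U'$ and satisfies
$c(gh)=c(g)+g\,c(h)$. Any Levi decomposition of $G'$ provides one.

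\begin{lem}\label{lem:criterion}
  Let $G\subset G'$ be a closed subgroup with $U'G=G'$ and $G\neq G'$. Then there
  are a nonzero $G'$-linear endomorphism $d$ of $V$ and a vector $v\in V$ such that
  $d(c(g))=gv-v$ for all $g\in G$.
\end{lem}
\begin{proof}
  A closed subgroup of $U'$ which surjects onto $V$ is all of $U'$. Hence the image
  of $G\cap U'$ in $V$ is a proper subspace. It is stable under $G$, and so under
  $G'$. As $V$ is semisimple, some nonzero $G'$-linear $d$ kills this subspace. The
  cocycle $d\circ c$ on $G$ vanishes on $G\cap U'$. It therefore descends to the
  reductive group $G/(G\cap U')=G'/U'$, where every cocycle is a coboundary.
\end{proof}

\subsection{Kummer theory}

\begin{dfi}
  Let $M\in\MM(k)$.
  \begin{enumerate}
  \item $M$ is \emph{of abelian type} if $\gr^{W}\overline{M}$ belongs to the
    Tannakian category generated by the motives of abelian varieties over $\kb$.
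  \item $M$ has \emph{full Kummer image at $\ell$} if
    $U(M)_{\Q_{\ell}}\subset G_{\ell}(M)$.
  \end{enumerate}
\end{dfi}

Both properties are insensitive to finite extensions of $k$. The second is automatic
for pure motives.

\begin{fac}[{Jossen \cite[Thm.~1]{Jossen}}]\label{fac:jossen}
  Let $M$ be a 1-motive over $k$, with Mumford--Tate Lie algebra $\mathfrak{h}$. The
  Lie algebra of $\rho_{\ell}(\Gamma)$ contains
  $W_{-1}\mathfrak{h}\otimes\Q_{\ell}$. By Fact~\ref{fac:andre}, $M$ thus has full
  Kummer image at every prime.
\end{fac}

Let $\mathbf{MT}(k)$ be the Tannakian category of mixed Tate motives over $k$,
defined inside Voevodsky's triangulated category \cite{DG}. The latter has a monoidal
realization in the derived category of Nori motives which lifts the Betti realization
\cite[\S7]{CG} and is compatible with the $\ell$-adic one \cite{Tubach}. It restricts to
an exact tensor functor $\mathbf{MT}(k)\to\MM(k)$. By a mixed Tate motive in $\MM(k)$ we
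mean an object in its image.

\begin{fac}[{\cite[\S1]{DG}, \cite{Soule}}]\label{fac:soule}
  The simple objects of $\mathbf{MT}(k)$ are the $\Q(n)$. For $n\geq1$ one has
  $\Ext^{1}(\Q(0),\Q(n))=K_{2n-1}(k)\otimes\Q$, and for odd $\ell$ the realization map
  \[
    K_{2n-1}(k)\otimes\Q_{\ell}\to\hh^{1}(\Gamma,\Q_{\ell}(n))
  \]
  is injective.
\end{fac}

For $n=1$ the injectivity is classical Kummer theory.

\begin{pro}\label{pro:kummer}
  Suppose that $\overline{M}$ belongs to the Tannakian category generated by 1-motives
  and mixed Tate motives. Then $M$ is of abelian type and has full Kummer image at every
  odd prime.
\end{pro}
\begin{proof}
  The first assertion holds because $\gr^{W}$ is an exact tensor functor. Fix an odd
  prime $\ell$. The second assertion is proved in three steps.

  \begin{enumerate}[wide,itemsep=.6em,label=\textbf{Step \arabic*}.]
  \item Let $M$ come from an object of $\mathbf{MT}(k)$ having $\Q(1)$ as a summand. Let
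    $G'=U'\rtimes\Gm$ be the Tannakian group of that object. Then
    $G_{\ell}(M)\subset G(M)_{\Q_{\ell}}\subset G'_{\Q_{\ell}}$, and $G_{\ell}(M)$
    surjects onto $\Gm$. Suppose $G_{\ell}(M)\neq G'_{\Q_{\ell}}$. Apply
    Lemma~\ref{lem:criterion} and project onto a summand of $V$. This yields a nonzero
    $\Gm$-linear map $d:V_{\Q_{\ell}}\to\Q_{\ell}(n)$, for some $n\geq1$, such that
    $d\circ c$ is a coboundary on $\Gamma$. The class of $d\circ c$ in
    \[
      \hh^{1}(G',\Q(n))\otimes\Q_{\ell}\subset
      \Ext^{1}_{\mathbf{MT}(k)}(\Q(0),\Q(n))\otimes\Q_{\ell}
    \]
    is nonzero, as one sees by restricting to $U'$. This contradicts
    Fact~\ref{fac:soule}. So the three groups are equal, and $M$ has full Kummer image.

  \item Let $M=M_{1}\oplus M_{2}$, with $M_{1}$ a 1-motive and $M_{2}$ as in Step~1.
    Assume that the Tannakian category generated by $M_{1}$ contains all the subquotients
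    \begin{equation}\label{eq:twostep}
      W_{2j}M_{2}/W_{2j-4}M_{2}.
    \end{equation}
    Write $\fg(-)$ and $\fl(-)$ for the Lie algebras of $G(-)$ and $G_{\ell}(-)$, extended
    to $\overline{\Q}_{\ell}$. Choose a Frobenius element as in Fact~\ref{fac:nori}(2).
    The weights of its eigenvalues define a grading of $M\otimes\overline{\Q}_{\ell}$ which
    splits $W$. All our Lie algebras are normalized by this element, hence graded, and the
    projections $\fl(M)\to\fl(M_{i})$ are graded and surjective. We must show
    $\fl(M)_{w}=\fg(M)_{w}$ for $w<0$. For $M_{1}$ and $M_{2}$ this is known, by
    Fact~\ref{fac:jossen} and Step~1. It is therefore enough to find, for each $w<0$, an
    index $i$ such that $\fg(M)_{w}\to\fg(M_{i})_{w}$ is injective.

    If $w\leq-3$ take $i=2$, since $\End(M_{1})$ has weights $\geq-2$. If $w=-1$ take
    $i=1$, since $\End(M_{2})$ has only even weights. If $w=-2$ take $i=1$ again. Indeed,
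    an element of $\fg(M)_{-2}$ which is zero on $M_{1}$ is zero on the motives
    \eqref{eq:twostep}. Being homogeneous of degree $-2$, it is then zero on $M_{2}$.

  \item In general we may enlarge $k$ and assume that $\overline{M}$ lies in the Tannakian
    category generated by $\overline{M}_{1}\oplus\overline{M}_{2}$, with $M_{1}$ a 1-motive
    and $M_{2}$ as in Step~1. Up to a Tate twist, each motive \eqref{eq:twostep} is an
    extension of a power of $\Q(0)$ by a power of $\Q(1)$, classified by a matrix with
    entries in $k^{\times}\otimes\Q$. It is thus, up to a twist, a subquotient of a sum of
    1-motives $[\Z\to\Gm]$. Adding these to $M_{1}$, we arrange the assumption of Step~2.
    The projection
    \[
      G(M\oplus M_{1}\oplus M_{2})^{0}\to G(M_{1}\oplus M_{2})^{0}
    \]
    is an isomorphism. So $M\oplus M_{1}\oplus M_{2}$ has full Kummer image. The same
    follows for $M$, because a surjection of algebraic groups maps the unipotent radical
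    onto the unipotent radical.\qedhere
  \end{enumerate}
\end{proof}

\section{Main result}\label{sec:main}

In view of Proposition~\ref{pro:kummer}, the following statement contains the theorem of the
introduction.

\begin{thm}\label{thm:main}
  There is an algorithm which takes as input a number field $k\subset\CC$ and a presented
  motive $M$ over $k$, and which has the following properties.
  \begin{enumerate}
  \item If it halts, its output is $G(M)$.
  \item It halts whenever $M$ is of abelian type and has full Kummer image at some prime.
  \end{enumerate}
\end{thm}
\begin{proof}
  The algorithm runs in parallel through all triples $(\ell,C,G')$. Here $\ell$ is a prime,
  $C$ is a curve over $k$ as in \S\ref{sec:jacobians}, and $G'$ is a majorant of
  $G:=G(M\oplus N)$, where $N=\hh^{1}(C)$. Each triple is subjected to three tests.
  \begin{enumerate}[label=(T\arabic*)]
  \item The image of $\Lie G'\to\End(N)$ is $\Lie G(N)$, and the kernel consists of nilpotent
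    matrices.
  \end{enumerate}
  This is decidable by Proposition~\ref{pro:curve}. If it holds, then the kernel is the Lie
  algebra of the unipotent radical $U'$ of $G'$, because $G(N)$ is reductive. We then compute
  $V=U'/[U',U']$ and find a Levi cocycle $c:G'\to V$ over $\Q$ by search.
  \begin{enumerate}[label=(T\arabic*),start=2]
  \item $\rho_{\ell}(\Gamma)$ meets every geometric connected component of $G'$.
  \item There are $g_{1},\dots,g_{t}\in\rho_{\ell}(\Gamma)$ for which the linear map
    \[
      (\End(V)\oplus V)\otimes\Q_{\ell}\to V_{\Q_{\ell}}^{t},\qquad
      (d,v)\mapsto\bigl(d(c(g_{i}))-g_{i}v+v\bigr)_{i}
    \]
    is injective.
  \end{enumerate}
  Both are semi-decidable by Proposition~\ref{pro:lower}. For (T2), if $G'$ has $t$ geometric
  components, one looks for $g_{1},\dots,g_{t}\in\rho_{\ell}(\Gamma)$ and for functions
  $\Phi_{ij}$ in the ideal of $G'^{0}$ with $\prod_{i<j}\Phi_{ij}(g_{i}^{-1}g_{j})\neq0$. For
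  (T3) one looks for a nonzero minor of the required size. As soon as a triple has passed all
  three tests, the algorithm returns the image of $G'$ in $\GL(M)$.

  \begin{proof}[Proof of (1)]
    Suppose that $(\ell,C,G')$ passes. We know that $G\subset G'$, and that $G$ surjects onto
    $G(N)$. By (T1) we have $G'^{0}=U'G^{0}$. Since
    $\rho_{\ell}(\Gamma)\subset G(\Q_{\ell})$, (T2) gives $G'=U'G$. If $G\neq G'$, then
    Lemma~\ref{lem:criterion} produces a nonzero element $(d,v)$ in the kernel of the map in
    (T3). So $G=G'$, and the output is $G(M)$.
  \end{proof}

  \begin{proof}[Proof of (2)]
    Let $M$ have full Kummer image at $\ell$. Every abelian variety over $\kb$ is a factor of
    one defined over $k$, by Weil restriction. Every abelian variety over $k$ is a quotient of
    a Jacobian \cite[Thm.~10.1]{MilneJ}. Hence there is a curve $C$ such that
    $\gr^{W}\overline{M}$ lies in the Tannakian category generated by $\overline{N}$. We check
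    that $(\ell,C,G)$ passes. This suffices, since $G$ is one of its own majorants.

    The kernel of $G(\overline{M}\oplus\overline{N})\to G(\overline{N})$ acts trivially on
    $\gr^{W}(M\oplus N)$, so it is unipotent. This gives (T1). Together with
    Fact~\ref{fac:andre} it shows that $G(\overline{M}\oplus\overline{N})$ is connected. So
    (T2) follows from Fact~\ref{fac:nori}(1).

    Let $U$ be the unipotent radical of $G$. It acts trivially on $N$ and maps isomorphically
    onto $U(M)$. We claim that $U_{\Q_{\ell}}\subset G_{\ell}(M\oplus N)$. By assumption
    $U(M)_{\Q_{\ell}}$ is a normal unipotent subgroup of $G_{\ell}(M)$. It is therefore
    contained in the image of the unipotent radical of $G_{\ell}(M\oplus N)$. That radical acts
    trivially on $N\otimes\Q_{\ell}$, which is a semisimple $\Gamma$-module by
    Lemma~\ref{lem:span}. The claim follows.

    Now let $(d,v)$ satisfy $d(c(g))=gv-v$ for all $g\in\rho_{\ell}(\Gamma)$. This identity then
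    holds on the Zariski closure, and in particular on $U_{\Q_{\ell}}$. There the right hand side
    vanishes and $c$ is surjective, so $d=0$. Hence $v$ is fixed by $\Gamma$. But $V$ is a
    subquotient of $W_{-1}\End(M\oplus N)$, so $v=0$ by Fact~\ref{fac:nori}(2). As the space of
    pairs $(d,v)$ is finite dimensional, finitely many $g$ already force $(d,v)=0$. This is (T3).
  \end{proof}
  The theorem is proved.
\end{proof}

\begin{cor}\label{cor:applications}
  The following can be computed.
  \begin{enumerate}
  \item The Mumford--Tate group of $\hh^{1}(X,Y)$, for any pair over $\overline{\Q}$. This includes
    abelian varieties and 1-motives.
  \item The space of Hodge classes in $\hh^{2p}(X^{\an};\Q)$, for any smooth projective $X$ over
    $\overline{\Q}$ such that $\hh^{2p}(X)$ is of abelian type.
  \item The space of morphisms between two presented motives $M$ and $M'$ which satisfy the
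    hypothesis of Proposition~\ref{pro:kummer}. In particular it is decidable whether they are
    isomorphic.
  \end{enumerate}
\end{cor}
\begin{proof}
  (1) The motive $\hh^{1}(X,Y)$ is dual to a 1-motive \cite{ABV}. By Fact~\ref{fac:andre} its
  Mumford--Tate group is the identity component of its motivic Galois group. For a 1-motive
  $[\Z^{n}\to S]$ take $X=S$, and let $Y$ consist of the origin and the images of the basis vectors.
  Up to trivial summands, the 1-motive is dual to $\hh^{1}(X,Y)$.

  (2) Let $M=\hh^{2p}(X)\oplus\hh^{2}(\mathbb{P}^{1})$. It is semisimple and of abelian type, so the
  theorem computes $G(M)$. The group $G(\overline{M})$ is a quotient of the Mumford--Tate group of an
  abelian variety, by Fact~\ref{fac:andre}. It therefore equals both $G(M)^{0}$ and the Mumford--Tate
  group of $M$. The Hodge classes are its invariants in $\hh^{2p}(X)(p)$.

  (3) The morphisms are the $G(M\oplus M')$-linear maps $M\to M'$. If the dimensions agree, an
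  isomorphism exists exactly when the determinant does not vanish identically on this space.
\end{proof}

\begin{rem}
  The formal periods of the Tannakian category generated by $M$ form the coordinate ring of a torsor
  under $G(M)_{k}$ \cite[Ch.~13]{HMS}. For $M$ as in Theorem~\ref{thm:main}(2), the dimension of this
  ring is therefore computable. Grothendieck's period conjecture identifies it with the transcendence
  degree of the field generated by the periods of $M$. Wherever the conjecture holds for such an $M$,
  we thus obtain an algorithm for that transcendence degree. Results in the direction of the conjecture
  have recently been announced by OpenAI and by Goel; see the account in \cite{Xiang}. We have not used
  them.
\end{rem}

\appendix
\section{Computing cohomology}\label{sec:coh}

Algorithms for singular cohomology are standard. Algorithms for \'etale cohomology with its Galois action
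are given in \cite{PTvL,MO}. We need the Galois action \emph{in a basis of singular cohomology}, and for
pairs. We therefore include a proof, which follows the method of \cite{PTvL}.

The complex points of a variety over $\kb$ form a semi-algebraic set defined over the real algebraic
numbers. First order statements about such sets are decidable, and they can be triangulated effectively
and compatibly with given subsets \cite[Ch.~5, 11]{BPR}. In particular, for a pair $(X,Y)$ one can compute
a finite simplicial pair $(K,L)$, embedded semi-algebraically in $(X^{\an},Y^{\an})$, together with a
semi-algebraic deformation retraction onto it. Semi-algebraic maps between such models have simplicial
approximations after subdivision. These can be found because the star condition is decidable. One obtains
the following.

\begin{fac}\label{fac:betti}
  The groups $\hh^{n}(X^{\an},Y^{\an})$ with coefficients in $\Z$, $\Q$ or $\Z/q$ are computable. So are
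  the edge maps and the K\"unneth maps.
\end{fac}

\begin{lem}\label{lem:galois}
  Given a vertex $(X,Y,n)$ over $k$ and an integer $q\geq1$, one can compute a finite Galois extension
  $k'/k$ and an action of $\Gal(k'/k)$ on $\hh^{n}(X^{\an},Y^{\an};\Z/q)$ which induces the action of
  $\Gamma$ given by comparison with \'etale cohomology.
\end{lem}
\begin{proof}
  Let $\mathcal{F}$ be the sheaf $\Z/q$ on $(X\smallsetminus Y)_{\kb}$, extended by zero to $X_{\kb}$. Since
  $X$ is quasi-projective, the \'etale cohomology of $\mathcal{F}$ agrees with its \v{C}ech cohomology
  \cite[III.2.17]{MilneE}. So every class is represented by an \'etale surjection $Z\to X_{\kb}$, with $Z$
  affine, together with a cocycle $z$. Explicitly, $z$ is a $\Z/q$-valued function on the set of connected
  components of the $(n+1)$-fold fiber power of $Z$, and it vanishes on the components whose image meets $Y$.
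  Such pairs $(Z,z)$ can be enumerated.

  We can compute the singular class of $(Z,z)$ as follows. Let $(K,L)$ be as above. The map
  $Z^{\an}\to X^{\an}$ is a surjective local homeomorphism and $K$ is compact. Hence after finitely many
  barycentric subdivisions it has a continuous section $s_{a}$ over the closed star of each vertex $a$ of $K$.
  The image of such a section is a connected component of the preimage of the star. It is therefore
  semi-algebraic, and we can find the subdivision and the sections. On a simplex with vertices
  $a_{0},\dots,a_{n}$, the map $(s_{a_{0}},\dots,s_{a_{n}})$ takes values in a single component of the fiber
  power. Assign to the simplex the value of $z$ on that component. This defines a simplicial cocycle on $K$
  which vanishes on $L$. It is the pullback of $z$ to the cover of $K$ by open stars, so it represents the image
  of $(Z,z)$ under the comparison isomorphism.

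  Enumerate pairs $(Z,z)$ until every element of the finite group $\hh^{n}(K,L;\Z/q)$ has been represented. Let
  $k'/k$ be a finite Galois extension over which these covers, and the components of their fiber powers, are
  defined. An element $\sigma\in\Gal(k'/k)$ sends the class of $(Z,z)$ to the class of the conjugate pair
  $({}^{\sigma}Z,{}^{\sigma}z)$, which we compute in the same way.
\end{proof}

\end{document}
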